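# The Escauriaza–Seregin–Šverák theorem with two velocity components, two vorticity components, or one directional derivative

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-energy solution of the three-dimensional Navier–Stokes equations stays regular as long as a single Riesz transform of the velocity, $R_3u$, stays bounded in $L^3$. No smallness is assumed. Consequently, each of the conditions
$$u_1,u_2\in L^\infty_tL^3_x,\qquad \omega_1,\omega_2\in L^\infty_tL^{3/2}_x,\qquad \partial_3u\in L^\infty_tL^{3/2}_x$$
implies regularity. This settles the endpoint cases of the Bae–Choe, Chae–Choe and Kukavica–Ziane criteria. We also obtain the criterion $\partial_3u\in L^p_tL^q_x$, $2/p+3/q=2$, in the whole range $3/2\le q\le\infty$.

## 1. Introduction

Consider
$$\partial_tu+u\cdot\nabla u+\nabla\pi=\Delta u,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3 .$$
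Let $R_j=\partial_j(-\Delta)^{-1/2}$ and $\omega=\operatorname{curl}u$. A *smooth solution on $[0,T)$*, $T<\infty$, is a solution that lies in $C([0,T);H^m)$ for every $m$, with $\pi=R_iR_j(u_iu_j)$. It has a weak $L^2$ limit $u(T)$.

### Previous results

Escauriaza, Seregin and Šverák [ESS] proved that $u\in L^\infty_tL^3_x$ implies regularity. Phuc [P] extended this to the Lorentz spaces $L^{3,s}$, $s<\infty$. Three classical scale-invariant criteria involve only part of the solution.

* **Two velocity components.** Bae and Choe [BC] treated $u_1,u_2\in L^p_tL^q_x$ with $2/p+3/q=1$, $q>3$. At $q=3$, Wang and Zhang [WZ] proved regularity under the additional assumptions $u_3\in L^\infty_t BMO^{-1}$ and $u_3(t)\in VMO^{-1}$. The related result [LZ] also assumes a critical bound on all three components.
* **Two vorticity components.** Chae and Choe [CC] treated $\omega_1,\omega_2\in L^p_tL^q_x$ with $2/p+3/q=2$, $3/2<q<\infty$.
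* **One directional derivative.** Kukavica and Ziane [KZ] treated $\partial_3u\in L^p_tL^q_x$ with $2/p+3/q=2$, $9/4\le q\le3$. After work by several authors, Chen, Fang and Zhang [CFZ] reached $3/2<q\le6$. Chen, Le and Qian [CLQ] reached $3/2<q<\infty$ with the smaller space $L^{p,1}_tL^q_x$.

For the last two criteria, the endpoint $q=3/2$ is stated as an open problem in Miller's survey [M, §2].

### New results

Define the critical Morrey quantity
$$\mathcal M(f)=\sup_{x\in\mathbb R^3,\ r>0}\ \frac1r\int_{B_r(x)}|f|^2 .$$

**Theorem 1.** Let $u$ be a smooth solution on $[0,T)$.

1. If $R_3u\in L^\infty(0,T;L^{3,\infty})$, then $\sup_{t<T}\mathcal M(u(t))<\infty$.
2. If $R_3u\in L^\infty(0,T;L^{3,s})$ for some $3\le s<\infty$, then $u$ extends smoothly beyond $T$.

Since $L^{3,3}=L^3$, part 2 contains the whole-space theorems of [ESS] and [P].

**Corollary 2.** A smooth solution on $[0,T)$ extends beyond $T$ under any one of the following conditions:

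* (a) $u_1,u_2\in L^\infty(0,T;L^3)$;
* (b) $\partial_3u\in L^\infty(0,T;L^{3/2})$;
* (c) $\omega_1,\omega_2\in L^\infty(0,T;L^{3/2})$.

*Proof.* For (a), use $R_3u_3=-R_1u_1-R_2u_2$. For (b), use $\|R_3u\|_3\lesssim\|\partial_3u\|_{3/2}$. Finally, $\partial_3u-\nabla u_3=(\omega_2,-\omega_1,0)$, so $\partial_3u$ is the Leray projection of $(\omega_2,-\omega_1,0)$. Thus (c) implies (b). ∎

**Theorem 3.** A smooth solution on $[0,T)$ extends beyond $T$ if
$$\partial_3u\in L^p(0,T;L^q),\qquad \frac2p+\frac3q=2,\qquad \frac32\le q\le\infty .$$

The cases $q=3/2$ and $6<q\le\infty$ are new. We prove $q=3/2$ and $3<q\le\infty$, and quote [CFZ] for the rest.

By weak–strong uniqueness, the continuation criteria above give regularity on $(0,T]$ for Leray–Hopf solutions satisfying the strong energy inequality. We do not address the Serrin condition on a single velocity component.

### The method

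The hypotheses give no direct critical bound on $u$, because they allow tall, nearly two-dimensional vortices of arbitrarily large Reynolds number. The main step is therefore Theorem 1(1).

Suppose that $\mathcal M(u)$ reaches a large value $N^2$. We use a weight, homogeneous of degree $-1$ at large distances, whose integral along every vertical line is the same. All its derivatives are then $x_3$-derivatives of decaying functions, so the hypothesis enters the energy flux. As the core of the weight shrinks by a factor two, the weighted energy gains at most $O(N)$ and loses the dissipation.

This lets us find an earlier time, before which the dissipation is only $O(N)$ per dyadic scale on average. At that time the solution is compact in the *Euler* scaling. Its limit is a planar ancient Euler flow, which vanishes by conservation of vorticity. So there was too little energy available to reach $N^2$.

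Weighted local energy estimates adapted to one direction were introduced by Chae and Wolf [CW] and developed in [WWZ, CLQ]. The subtraction of a vertical mean in Lemma 4 follows [CLQ]. The last step, in Section 7, follows [ESS].

**Notation.** We write $x=(x',z)\in\mathbb R^2\times\mathbb R$, $\nabla'=(\partial_1,\partial_2)$, $B_R=B_R(0)$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t)$. For a ball $B$, $\lambda B$ is its concentric dilate. We put $E_0=\|u(0)\|_2^2$.

## 2. The energy flux in a ball

A smooth solution $v$ with viscosity $\nu$ satisfies
$$\partial_t|v|^2+\operatorname{div}J+2\nu|\nabla v|^2=0,\qquad J=(|v|^2+2\pi)v-\nu\nabla|v|^2. \tag{2.1}$$

In this section time is fixed. We assume that $v\in\bigcap_mH^m$, $\mathcal M(v)\le1$, $\pi=R_iR_j(v_iv_j)$ and $0<\nu\le1$. For a ball $B$ of radius $r$, put
$$a_B^2=\frac1r\sum_{k\ge0}8^{-k}\int_{2^kB}|v|^2\le\frac43,\qquad G_B=1+\Big(r\int_{3B}|\nabla v|^2\Big)^{1/2},$$
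$$Y_B=1+\sum_{k\ge0}8^{-k}(2^kr)^{1/5}\|\nabla v\|_{L^{5/3}(2^kB)} .$$
The endpoint hypothesis will be used in the form
$$\partial_3v=\operatorname{div}F,\qquad \|F\|_{L^{5/2}(B_R(x))}\le\kappa R^{1/5}\quad\text{for all }x,R. \tag{2.2}$$
Taking $F=\nabla\Delta^{-1}\partial_3v$ shows that (2.2) holds with $\kappa=C\|R_3v\|_{L^{3,\infty}}$.

**Lemma 4.** Let $\zeta\in C_c^\infty(B)$ satisfy $|\nabla^k\zeta|\le r^{-k}$ for $k\le2$.

(a) We have
$$\int_B\big(|v|^3+|\pi|^{3/2}\big)+\Big|\int\zeta J\Big|\lesssim G_B .$$

(b) Under (2.2),
$$\Big|\int\partial_3\zeta\,|v|^2\Big|\lesssim\kappa Y_B,\qquad r\Big|\int\partial_3\zeta\,J\Big|\lesssim\kappa\big(G_B^{19/10}+Y_B\big).$$

(c) If $3<q<\infty$ and $\beta=\|\partial_3v\|_q$, then
$$\Big|\int\partial_3\zeta\,|v|^2\Big|+r\Big|\int\partial_3\zeta\,J\Big|\lesssim_q r^{2-3/q}\beta\,a_B\,G_B^{5/(2q)} .$$

*Proof.* By scaling and translation, take $B=B_1$, and drop the subscript $B$. Let $Z=\{|x'|<2,\ |z|<2\}\subset B_3$.

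*Preliminaries.* Let $k_{ij}$ be the kernel of $R_iR_j$ multiplied by a smooth function that vanishes on $B_{1/4}$ and equals $1$ outside $B_{1/2}$. For a matrix field $A$, define
$$T^{\rm far}A=k_{ij}*A_{ij},\qquad T^{\rm near}A=R_iR_jA_{ij}-T^{\rm far}A,$$
and split $\pi=\pi^{\rm near}+\pi^{\rm far}$ accordingly. Since $|\nabla^mk|\lesssim(1+|x|)^{-3-m}$,
$$\|\pi^{\rm far}\|_{W^{1,\infty}(B_1)}\lesssim a^2 . \tag{2.3}$$

The operator $T^{\rm near}$ commutes with translations, and its kernel is supported in $\overline B_{1/2}$. Riesz transforms are bounded on $L^\sigma_zL^\tau_{x'}$ for $1<\sigma,\tau<\infty$ [Liz]. Hence so are $T^{\rm near}$ and its adjoint, on functions supported in $Z$.

Combine the planar Gagliardo–Nirenberg inequality on each slice of $Z$ with the trace inequality $\sup_z\|v(\cdot,z)\|_{2}^2\lesssim\|v\|_{L^2(Z)}\|v\|_{H^1(Z)}$. This gives
$$\|v\|_{L^\sigma_zL^\tau_{x'}(Z)}\lesssim a^{1-\theta}G^\theta,\qquad \theta=\frac32-\frac1\sigma-\frac2\tau, \tag{2.4}$$
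whenever $2\le\sigma,\tau<\infty$ and $\sigma(1-2/\tau)\le2$.

*Proof of (a).* Cover $B_2$, with bounded overlap, by balls $B'\subset B_3$ of radius $\varrho=1/(4G)$. On each of them $\|v\|_{L^2(B')}\le\varrho^{1/2}$. Thus, with all norms taken on $B'$,
$$\|v\|_3^3\lesssim\|v\|_2^{3/2}\big(\|\nabla v\|_2+\varrho^{-1}\|v\|_2\big)^{3/2}\lesssim\varrho\|\nabla v\|_2^2+\varrho^{-1}\|v\|_2^2 .$$
Summing gives $\int_{B_2}|v|^3\lesssim G$. The pressure bound follows from (2.3) and the $L^{3/2}$ bound for $T^{\rm near}$. The viscous part of $\int\zeta J$ is $O(1)$ after integration by parts.

*The quadratic terms in (b) and (c).* We have $\int\partial_3\zeta\,|v|^2=-2\int\zeta v\cdot\partial_3v$. In case (b) this is $O(\kappa\|\nabla(\zeta v)\|_{5/3})=O(\kappa Y)$. In case (c) it is $O(\beta a)$. The viscous part of $\int\partial_3\zeta\,J$ has the same form, with $\nu\nabla\zeta$ in place of $\zeta$.

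*The far pressure.* Write
$$\int\partial_3\zeta\,\pi^{\rm far}v=-\int\zeta\pi^{\rm far}\partial_3v-\int\zeta v\,\partial_3\pi^{\rm far}.$$
By (2.3), the first term is $O(\kappa)$ in case (b) and $O(\beta a^2)$ in case (c). For the second term, use
$$\partial_3\pi^{\rm far}(x)=2\int k_{ij}(x-y)\,v_i(y)\,\partial_3v_j(y)\,dy .$$
In case (b), substitute $\partial_3v=\operatorname{div}F$ and integrate by parts. Hölder's inequality on dyadic shells then gives, for $x\in B_1$,
$$|\partial_3\pi^{\rm far}(x)|\lesssim\kappa\sum_{R=1,2,4,\dots}R^{1/5}\Big(R^{-3}\|\nabla v\|_{L^{5/3}(B_R)}+R^{-4}\|v\|_{L^{5/3}(B_R)}\Big)\lesssim\kappa Y,$$
since $\|v\|_{L^{5/3}(B_R)}\lesssim R^{4/5}$. In case (c), $\|v\|_{L^{q'}(B_R)}\lesssim R^2$ gives $|\partial_3\pi^{\rm far}|\lesssim\beta$. So the second term is $O(\kappa Y)$ or $O(\beta a)$, respectively.

*The local cubic term.* Put $S(A)=\operatorname{tr}A+2T^{\rm near}A$. It remains to estimate
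$$I=\int\partial_3\zeta\;v_i\,S(v\otimes v).$$
Let $U(x')=\frac14\int_{-2}^2v\,dz$ and $w=v-U$. On $Z$, the field $U$ satisfies the same $H^1$ bound and the same bounds (2.4) as $v$. The function $U_iS(U\otimes U)$ does not depend on $z$, so its integral against $\partial_3\zeta$ vanishes. Therefore
$$I=\int w\cdot f,\qquad f=\partial_3\zeta\;S(v\otimes v)\,e_i+S^*(U_i\partial_3\zeta)\,(v+U).$$
Here $S^*$ takes values in the symmetric matrices, and $f$ is supported in $\overline B_{3/2}$.

Let $\bar f=\frac14\int_{-2}^2f\,dz$. Define $\Xi=\int_{-2}^z(f-\bar f)\,dz'$ in $Z$, and extend it by zero. Then $\Xi\in W^{1,\infty}(\mathbb R^3)$ and
$$I=-\int\partial_3v\cdot\Xi .$$

In case (b), it follows that
$$|I|\lesssim\kappa\|\nabla\Xi\|_{5/3}\lesssim\kappa\big(\|f\|_{5/3}+\|\nabla'f\|_{L^{10/9}_zL^{5/3}_{x'}}\big).$$
By the product rule, Hölder's inequality and (2.4),
$$|I|\lesssim\kappa\big(\|v\|_{L^{10/3}(Z)}^2+G\,\|v\|_{L^{5/2}_zL^{10}_{x'}(Z)}\big)\lesssim\kappa\,G^{19/10}.$$

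In case (c), let $1/s=1-1/(2q)$. Then
$$|I|\le\beta\|\Xi\|_{q'}\lesssim\beta\|f\|_{L^s_zL^{q'}_{x'}}\lesssim\beta\|v\|^2_{L^{2s}_zL^{2q'}_{x'}(Z)}\lesssim\beta\,a^{2-5/(2q)}G^{5/(2q)} .$$
Since $a\lesssim1$ and $2-5/(2q)\ge1$, this proves (c). ∎

## 3. A weight with constant vertical mass

Fix a smooth function $\eta:[0,\infty)\to[1,\infty)$ with $\eta=1$ near $0$ and $\eta(s)=s$ for $s\ge2$. For $h>0$, set
$$H(x')=h\,\eta(|x'|/h)\simeq h+|x'|,\qquad \Phi_h(x)=\frac1H\Big(1+\frac{z^2}{H^2}\Big)^{-30}\simeq\frac{H^{59}}{(H+|z|)^{60}} .$$
The integral $\int\Phi_h\,dz$ is a positive constant, independent of $x'$ and $h$. Direct differentiation gives
$$\nabla\Phi_h=\partial_3\Psi_h,\qquad h\,\partial_h\Phi_h=\partial_3\Theta_h, \tag{3.1}$$
where
$$\Psi_h=\Phi_h\Big(-\frac{z\nabla'H}{H},\,1\Big),\qquad \Theta_h=-z\,\Phi_h\,\frac{h\,\partial_hH}{H}.$$
The function $\Theta_h$ is supported in $\{|x'|\le2h\}$.

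Since $H$ is uniformly Lipschitz, there is a Whitney cover $\mathcal B_h$ of $\mathbb R^3$, with bounded overlap, by balls $B=B_r(y)$ such that $r$ is a power of two and $r\simeq H$ on $3B$. Take a subordinate partition of unity $\vartheta_B$ with $|\nabla^k\vartheta_B|\lesssim r^{-k}$, and write $n=n_B=1+|y_3|/r$. The following facts hold with absolute constants.

* We have $r\gtrsim h$ and $2^kB\subset B_{C2^knr}$.
* For each $r$ and each integer $j\ge1$, only $O(1)$ balls have radius $r$ and $j\le n<j+1$.
* Only balls with $r\simeq h$ meet the support of $\Theta_h$.
* On $3B$, for $k\le2$,
$$\Phi_h\simeq r^{-1}n^{-60},\qquad |\nabla^k\Phi_h|\lesssim r^{-1-k}n^{-60},\qquad r|\nabla^k\Psi_h|+|\nabla^k\Theta_h|\lesssim r^{-k}n^{-59}. \tag{3.2}$$

We will apply Lemma 4 to the pieces $\vartheta_B\Psi_h$ and $\vartheta_B\Theta_h$, normalized by (3.2). Sums over $r$ are always dyadic.

## 4. A planar Liouville lemma

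**Lemma 5.** Let $0\le\nu\le1$. Let $V=V(x',t)\in\mathbb R^3$ be a distributional solution, independent of $z$, of
$$\partial_tV+\operatorname{div}(V\otimes V)+\nabla P=\nu\Delta V,\qquad \operatorname{div}V=0\qquad\text{in }\mathbb R^3\times(-\infty,0).$$
Suppose that $V\in L^\infty(-\infty,0;L^2(\mathbb R^2))$ and
$$\epsilon(L):=\frac1L\int_{-L}^0\int_{|x'|<L}|\nabla V|^2\,dx'dt\longrightarrow0\qquad\text{as }L\to\infty .$$
Then $V=0$.

*Proof.* Let $V'=(V_1,V_2)$. The function $\Omega=\partial_1V_2-\partial_2V_1$ solves
$$\partial_t\Omega+\operatorname{div}(V'\Omega)=\nu\Delta\Omega\qquad\text{in }\mathbb R^2\times(-\infty,0). \tag{4.1}$$
Both $\Omega$ and $\nabla V'$ are locally square integrable in space-time. If we mollify (4.1) in $x'$, the commutator therefore tends to zero in $L^1_{\rm loc}$, by the DiPerna–Lions lemma [DL, Lemma II.1].

Let $\varphi(s)=\sqrt{1+s^2}-1$. This function is convex and Lipschitz, and $0\le\varphi(s)\le\min(|s|,s^2)$. Passing to the limit in the mollified equation gives
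$$\partial_t\varphi(\Omega)+\operatorname{div}(V'\varphi(\Omega))\le\nu\Delta\varphi(\Omega).$$
Test this with a cutoff supported in $\{|x'|<L\}$ and equal to $1$ on $\{|x'|<L/2\}$. Integrate from $t'$ to $t$, and average over $t'\in(-L,-L/2)$. For almost every $t\in(-L/2,0)$ and $L\ge1$, we get
$$\int_{|x'|<L/2}\varphi(\Omega(t))\lesssim\frac1L\int_{-L}^0\int_{|x'|<L}\big(\Omega^2+|V||\Omega|\big)\lesssim\epsilon(L)+\|V\|_{L^\infty L^2}\,\epsilon(L)^{1/2}.$$
Hence $\Omega=0$. The field $V'$ is divergence free, curl free and in $L^2$, so $V'=0$.

The other two components of the vorticity equation now say that $\partial_1V_3$ and $\partial_2V_3$ also solve (4.1). The same argument shows that they vanish, and so $V_3=0$. ∎

## 5. Proof of Theorem 1(1)

### 5.1. Normalization

Suppose that $\sup_{t<T}\mathcal M(u(t))=\infty$. Since $\mathcal M(u(t))\lesssim\|u(t)\|_3^2$ is bounded on compact subintervals of $[0,T)$, there is a sequence of parameters $(N,x_0,r_0,t_0)$ with $N\to\infty$, $t_0\to T$ and
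$$\sup_{t\le t_0}\mathcal M(u(t))\le N^2,\qquad \frac1{r_0}\int_{B_{r_0}(x_0)}|u(t_0)|^2\ge\frac{N^2}2 .$$
We suppress the index of the sequence. Note that $r_0\le2E_0/N^2\to0$. Define
$$v(x,t)=\frac{r_0}N\,u\Big(x_0+r_0x,\ t_0+\frac{r_0^2}Nt\Big),\qquad -S\le t\le0,\qquad S=\frac{Nt_0}{r_0^2}.$$
Then $v$ solves the Navier–Stokes equations with viscosity $\nu=1/N$, and
$$\mathcal M(v(t))\le1,\qquad \int_{B_1}|v(0)|^2\ge\frac12 . \tag{5.1}$$
The energy equality for $u$ gives
$$\|v(t)\|_2^2\le\frac{E_0\nu^2}{r_0},\qquad \int_{-S}^0\|\nabla v\|_2^2\,dt\le\frac{E_0\nu}{r_0}. \tag{5.2}$$

Under the hypothesis of Theorem 1(1), condition (2.2) holds at every time with
$$\kappa=K\nu,$$
where $K\ge1$ does not depend on $N$.

### 5.2. The weighted energy inequality

Let $b=1/300$ and $\rho_L(x')=(1+|x'|^2/L^2)^{-b/2}$. For $0<h\le\ell$, define
$$W_{h,\ell}=\sum_{\sigma=1,2,4,\dots}\sigma^{-2}\rho_{\sigma\ell}\,\Phi_{\sigma h},\qquad D(t,h)=\int W_{h,h}|\nabla v(t)|^2,\qquad \Gamma=(1+h^2D)^{1/2}.$$
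These weights satisfy
$$W_{h,h}\le W_{h,\ell}\lesssim\ell^b(h+|x|)^{-1-b},\qquad W_{h,\ell}\gtrsim h^{-1}\ \text{ on }B_h. \tag{5.3}$$

**Lemma 6.** Let $\ell$ be constant, let $h(t)\in(0,\ell]$ be $C^1$, and put $e(t)=\int W_{h(t),\ell}|v(t)|^2$. There is an absolute constant $C_1\ge1$ such that
$$e'+2\nu D\le\frac{C_1\kappa}{h^2}\Big(\Gamma^{19/10}+h|h'|\,\Gamma\Big)+C_1\Big(\frac h\ell\Big)^{1/2}\frac\Gamma{h^2}. \tag{5.4}$$

*Proof.* We first bound $Y_B$ and $G_B$ in terms of $\Gamma$. Let $R\gtrsim h$. The terms $\sigma=1$ and $\sigma\simeq R/h$ show that, on $B_R$,
$$W_{h,h}\gtrsim\Big(\frac hR\Big)^b\frac1R\left[\Big(\frac{|x'|}R\Big)^{59}+\Big(\frac hR\Big)^2\right].$$
Since $\int_0^1(s^{59}+\tau)^{-5}s\,ds\lesssim\tau^{-5+2/59}$, it follows that
$$\int_{B_R}W_{h,h}^{-5}\lesssim R^8(R/h)^{10+5b-4/59}.$$
Hölder's inequality and the choice of $b$ now give
$$R^{1/5}\|\nabla v\|_{L^{5/3}(B_R)}\lesssim(R/h)^{2+b/2-2/295}\,hD^{1/2}\lesssim(R/h)^{2-b}\,\Gamma .$$

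Let $B\in\mathcal B_{\sigma h}$ have parameters $r,n$, and write $\lambda=r/h\gtrsim\sigma$. On $3B$ we have $W_{h,h}\gtrsim\sigma^{-2}\lambda^{-b}r^{-1}n^{-60}$. Together with the previous estimate, this yields
$$G_B\lesssim\sigma n^{30}\lambda^{1+b/2}\,\Gamma,\qquad Y_B\lesssim n^2\lambda^{2-b}\,\Gamma . \tag{5.5}$$

By (2.1), (3.1) and (5.3), we have $e'+2\nu D\le I_1+I_2+I_3$, where
$$I_1=\sum_\sigma\sigma^{-2}\int\partial_3(\rho_{\sigma\ell}\Psi_{\sigma h})\cdot J,\qquad I_2=\frac{h'}h\sum_\sigma\sigma^{-2}\int\partial_3(\rho_{\sigma\ell}\Theta_{\sigma h})\,|v|^2,$$
$$I_3=\sum_\sigma\sigma^{-2}\int\Phi_{\sigma h}\nabla\rho_{\sigma\ell}\cdot J .$$
Because $\ell\ge h$, on a ball $B\in\mathcal B_{\sigma h}$ we have
$$|\nabla^k\rho_{\sigma\ell}|\lesssim(\sigma\ell)^b(\sigma\ell+r)^{-b-k}\le r^{-k}.$$
We insert the partition of unity and use (3.2) and (5.5) in each term.

Lemma 4(b) gives
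$$|I_1|\lesssim\frac\kappa{h^2}\sum_\sigma\sigma^{-2}\sum_{\lambda\gtrsim\sigma}\sum_{n\ge1}\lambda^{-2}n^{-59}\Big[\big(\sigma n^{30}\lambda^{1+b/2}\Gamma\big)^{19/10}+n^2\lambda^{2-b}\Gamma\Big]\lesssim\frac\kappa{h^2}\,\Gamma^{19/10}.$$
Here the largest power of $n$ is $n^{-2}$, and all powers of the dyadic variables $\sigma,\lambda$ are negative.

Only $\lambda\simeq\sigma$ contributes to $I_2$, so Lemma 4(b) gives
$$|I_2|\lesssim\kappa\,\frac{|h'|}h\sum_\sigma\sigma^{-2}\sigma^{2-b}\,\Gamma\lesssim\kappa\,\frac{|h'|}h\,\Gamma .$$

Finally, Lemma 4(a) gives
$$|I_3|\lesssim\frac\Gamma h\sum_\sigma\frac1\sigma\sum_r\Big(\frac rh\Big)^{b/2}\frac{(\sigma\ell)^b}{(\sigma\ell+r)^{1+b}}\lesssim\frac\Gamma{h^2}\Big(\frac h\ell\Big)^{1-b/2}.$$
This proves (5.4). ∎

### 5.3. Choice of the scale

Let $\delta=1/(2C_1K)$. Solve backward in time
$$h'=-\frac\delta h\big(1+h^2D(t,h)\big)^{1/2},\qquad h(0)=1 . \tag{5.6}$$
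For each $N$, the right side is continuous, locally Lipschitz in $h$, and bounded for $h\ge1$. So the solution exists on $[-S,0]$. It is decreasing, it does not depend on $\ell$, and
$$h(t)^2\ge1+2\delta|t| . \tag{5.7}$$
From now on, $D(t)=D(t,h(t))$.

In (5.4) we now have $C_1Kh|h'|\Gamma=\Gamma^2/2$. Young's inequality gives $C_1K\Gamma^{19/10}\le\Gamma^2/2+C(K)$. Also,
$$h^{-2}\Gamma^2=h^{-2}+D,\qquad h^{-2}\le h^{-2}\Gamma=\frac{|h'|}{\delta h}.$$
Hence there is $C_0=C_0(K)\ge1$ such that, whenever $h(t)\le\ell$,
$$e'+\nu D\le C_0\Big[\nu+\Big(\frac h\ell\Big)^{1/2}\Big]\frac{|h'|}h . \tag{5.8}$$

### 5.4. A time with little dissipation in its past

Let $t_1$ minimize
$$\Sigma(t)=C_0\log h(t)-\int_t^0D$$
on $[-S,0]$, and put $h_1=h(t_1)$. Then $\Sigma(t_1)\le\Sigma(0)=0$, and
$$\int_t^{t_1}D\le C_0\log\frac{h(t)}{h_1}\qquad\text{for }-S\le t\le t_1 . \tag{5.9}$$

We claim that $h_1\le3/r_0$ for large $N$. By (5.7), there is a time $t'$ with $h(t')=1/r_0$. Since $D\lesssim h^{-1}\|\nabla v\|_2^2$, estimate (5.2) gives $\int_{-S}^{t'}D\le CE_0\nu$. So if $h(t)>3/r_0$, then
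$$\Sigma(t)-\Sigma(t')\ge C_0\log3-CE_0\nu>0 .$$
This proves the claim. With (5.7), it implies
$$\frac{S-|t_1|}{h_1^2}\ge\frac{Nt_0}9-\frac1{2\delta}\longrightarrow\infty .$$

Rescale once more:
$$\tilde v(x,t)=h_1v(h_1x,\ t_1+h_1^2t),\qquad \tilde h(t)=h(t_1+h_1^2t)/h_1 .$$
These are defined on intervals that exhaust $(-\infty,0]$. The rescaling preserves the viscosity, the bound $\mathcal M\le1$, condition (2.2), and equation (5.6). Let $\tilde D$ be the corresponding dissipation.

By (5.6) and (5.9), for $L\ge1$,
$$\tilde h(-L)\le1+L+\big(C_0L\log\tilde h(-L)\big)^{1/2}.$$
Therefore, for some $C_2=C_2(K)$,
$$1\le\tilde h\le C_2L\ \text{ on }[-L,0],\qquad \int_{-L}^0\tilde D\le C_0\log(C_2L). \tag{5.10}$$

### 5.5. The Euler limit

By (5.10) and the Morrey bound, $\tilde v$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on each set $B_R\times(-L,0)$. By Lemma 4(a), the pressures are bounded in $L^{3/2}$ there. The Aubin–Lions lemma gives a subsequence with
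$$\tilde v\to V\quad\text{in }L^2_{\rm loc}(\mathbb R^3\times(-\infty,0]).$$
Since $\nu\to0$, the limit solves the Euler equations. Since $\kappa=K\nu\to0$, it satisfies $\partial_3V=0$. The bound $\mathcal M(V(t))\le1$, applied to large balls, then gives $\|V(t)\|^2_{L^2(\mathbb R^2)}\le1/2$.

By (5.6) and (5.10), $\tilde h$ is bounded in $H^1(-L,0)$. We may therefore assume that it converges locally uniformly to some $h_\infty\ge1$. We have $W_{h,h}\ge\rho_1\Phi_h$ for $h\ge1$, and $\int\Phi_{h_\infty(t)}\,dz$ is a fixed constant. Weak lower semicontinuity in (5.10) thus gives
$$\int_{-L}^0\int_{|x'|<L}|\nabla V|^2\,dx'dt\lesssim C_0L^b\log(C_2L)=o(L).$$
By Lemma 5, $V=0$.

### 5.6. The contradiction

Fix $\Lambda\ge C_2$, and take $\ell=\Lambda h_1$ in the definition of $e$. By scaling and (5.3),
$$\frac1{h_1^2}\int_{t_1-h_1^2}^{t_1}e(t)\,dt\lesssim\Lambda^b\int_{-1}^0\int\frac{|\tilde v|^2}{(1+|x|)^{1+b}}\,dx\,dt .$$
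The right side tends to zero. Indeed, $\tilde v\to0$ locally, and the Morrey bound shows that the region $|x|>R$ contributes $O(R^{-b})$ to the integral, uniformly in $N$.

Choose $t_*\in[t_1-h_1^2,t_1]$ with $e(t_*)\to0$. By (5.10), $h(t_*)\le C_2h_1\le\ell$. Moreover,
$$\Sigma(t_*)\le\Sigma(t_1)+C_0\log C_2\le C_0\log C_2 .$$
Integrating (5.8) over $[t_*,0]$, we obtain
$$e(0)\le e(t_*)+\nu\,\Sigma(t_*)+2C_0(C_2/\Lambda)^{1/2}\le o(1)+2C_0(C_2/\Lambda)^{1/2}.$$
On the other hand, (5.1) and (5.3) give $e(0)\ge c$ for an absolute constant $c>0$. For large $\Lambda$ this is a contradiction. Theorem 1(1) is proved. ∎

## 6. The Morrey bound for $3<q\le\infty$

**Proposition 7.** Let $u$ be a smooth solution on $[0,T)$ with $\partial_3u\in L^p(0,T;L^q)$, where $2/p+3/q=2$ and $3<q\le\infty$. Then $\sup_{t<T}\mathcal M(u(t))<\infty$.

### 6.1. The case $3<q<\infty$

Here $1<p<2$. Suppose the conclusion fails, and define $v$ as in §5.1, so that (5.1) and (5.2) hold. In this subsection, set
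$$h=(1-2t)^{1/2},\qquad e=\int\Phi_h|v|^2,\qquad D=\int\Phi_h|\nabla v|^2,$$
$$\beta=\|\partial_3v\|_q,\qquad m=D^{1/2}+\beta^{p/2}.$$
Fix $\theta\in(3/q,1)$. We claim that
$$\Big(\frac1R\int_{B_R}|v|^2\Big)^{1/2}\lesssim(Rm)^\theta\qquad\text{for }R\gtrsim h . \tag{6.1}$$

To prove this, let $U(x')=\int_0^1v(x',sH(x'))\,ds$. Then
$$\|\nabla U\|_{L^2(\mathbb R^2)}\lesssim D^{1/2},\qquad R^{-1/2}\|v-U\|_{L^2(B_R)}\lesssim R^{2-3/q}\beta\le(Rm)^{2/p}.$$
By the Morrey bound, the mean of $|U|$ over $\{L<|x'|<2L\}$ is $O(1/L)$ when $L\gtrsim h$. Poincaré's inequality on the discs of radii $R,2R,\dots,2^{j+1}R$ therefore gives
$$\|U\|_{L^2(|x'|<R)}\lesssim(j+1)RD^{1/2}+2^{-j}.$$
If $Rm\le1$, choosing $2^{-j}\simeq Rm$ proves (6.1). If $Rm>1$, then (6.1) follows from (5.1).

For $B\in\mathcal B_h$, estimates (6.1) and (3.2) imply
$$a_B\lesssim n^{3/2}\min\{1,(rm)^\theta\},\qquad G_B\lesssim n^{30}(1+rm).$$
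Now use (2.1), (3.1), Lemma 4(c), and $|h'|/h=h^{-2}$. The sum over $n$ converges, and we get
$$e'+2\nu D\lesssim\beta\sum_rr^{-3/q}\min\{1,(rm)^\theta\}(1+rm)^{5/(2q)}\lesssim\beta m^{3/q}\lesssim\beta D^{1-1/p}+\beta^p .$$
By Young's inequality, $e'\le C\nu^{1-p}\beta^p$.

Fix $\tau<T$, and integrate from $t=-N(t_0-\tau)/r_0^2$ to $0$. By (5.2), the initial value of $e$ is at most $CE_0N^{-5/2}(t_0-\tau)^{-1/2}$, which tends to zero. Undoing the scaling in the integral of $\beta^p$, we obtain
$$c\le e(0)\le o(1)+C\int_\tau^T\|\partial_3u\|_q^p\,dt .$$
This is false when $\tau$ is close to $T$.

### 6.2. The case $q=\infty$

In this subsection, norms of $u$ and of the pressure are taken on horizontal planes. Put
$$g(t)=\sup_x|\partial_3u|,\qquad e(z,t)=\|u\|_2^2,\qquad \mathcal E(t)=\sup_ze,\qquad G(z,t)=\|\nabla u\|_2 .$$
Let $\tilde\pi=\pi+u_3^2$. Let $\tilde\pi_\mu$, for dyadic $\mu$, be its Littlewood–Paley pieces in $x'$.

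After Fourier transformation in $x'$, the operator $(-\Delta)^{-1}$ has kernel $e^{-|\xi||s|}/(2|\xi|)$. When this kernel is differentiated twice, the Dirac term produces the part $-u_3^2$ of $\pi$. The remaining terms give
$$\tilde\pi_\mu(\cdot,z)=\int k_\mu(\cdot,s)*(u\otimes u)(\cdot,z-s)\,ds,\qquad \|k_\mu(\cdot,s)\|_1\lesssim\mu e^{-c\mu|s|},$$
where $\partial_sk_\mu$ is a measure of total mass $O(\mu)$.

Integrating (2.1) over a horizontal plane gives
$$\partial_te-\partial_z^2e+2G^2\le Cg\mathcal E+2\sum_\mu|I_\mu|,$$
where
$$I_\mu=\int u\cdot\nabla\tilde\pi_\mu\,dx'=\int(\partial_3u_3\,\tilde\pi_\mu+u_3\,\partial_3\tilde\pi_\mu)\,dx' .$$
We claim that
$$|I_\mu|\lesssim\min\big\{\mu^2\mathcal E^{3/2},\ g\mathcal E,\ \mu^{-1}g\mathcal E^{1/2}G\big\}. \tag{6.2}$$

The first bound follows from Bernstein's inequality, which gives $\|\nabla\tilde\pi_\mu\|_2\lesssim\mu^2\mathcal E$. The second follows from $\|\tilde\pi_\mu\|_1\lesssim\mathcal E$ and $\|\partial_3\tilde\pi_\mu\|_2\lesssim g\mathcal E^{1/2}$.

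For the third bound, the term $\int u_3\,\partial_3\tilde\pi_\mu$ involves only the part of $u_3$ at frequency $\simeq\mu$, whose $L^2$ norm is $O(G/\mu)$. In the other term, write $\tilde\pi_\mu=P_1+P_2$, where $P_1$ is obtained by replacing $(u\otimes u)(\cdot,z-s)$ with $(u\otimes u)(\cdot,z)$. Then
$$\|P_1\|_1\lesssim\mu^{-1}\|\nabla'(u\otimes u)\|_1\lesssim\mu^{-1}\mathcal E^{1/2}G,\qquad \|P_2\|_2\lesssim\mu^{-1}g\mathcal E^{1/2}.$$
Pair these with $\|\partial_3u_3\|_\infty\le g$ and $\|\partial_3u_3\|_2\le G$, respectively. This proves (6.2).

Use the first bound for $\mu\le g^{1/2}(1+\mathcal E)^{-1/4}$, the third for $\mu\ge g^{1/2}$, and the second in between. This gives
$$\sum_\mu|I_\mu|\lesssim g\mathcal E\log(2+\mathcal E)+g^{1/2}\mathcal E^{1/2}G .$$
Hence $\partial_te-\partial_z^2e\le Cg\mathcal E\log(2+\mathcal E)$. By the maximum principle,
$$\mathcal E(t)\le\mathcal E(0)+C\int_0^tg\,\mathcal E\log(2+\mathcal E)\,dt' .$$
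Since $g\in L^1(0,T)$, Osgood's lemma shows that $\mathcal E$ is bounded. Finally, $\mathcal M(u(t))\le2\mathcal E(t)$. Proposition 7 is proved. ∎

## 7. From the Morrey bound to regularity

Assume the hypothesis of Theorem 1(2) or of Proposition 7. In both cases we have shown that $\sup_{t<T}\mathcal M(u(t))<\infty$.

### 7.1. Scale-invariant bounds

As in [S], the Morrey bound controls the other scaled quantities. Let $E(r)=r^{-1}\iint_{Q_r(x,t)}|\nabla u|^2$, where $T/2\le t\le T$. The local energy identity, together with Lemma 4(a) applied to a fixed multiple of $u$, gives
$$E(r)\le C(1+E(6r))^{1/2}\le\tfrac12E(6r)+C .$$
Iterate down from $r\simeq\sqrt T$, and use Lemma 4(a) again. We find $A<\infty$ such that
$$\mathcal M(u(t))+\frac1r\iint_{Q_r(x,t)}|\nabla u|^2+\frac1{r^2}\iint_{Q_r(x,t)}\big(|u|^3+|\pi|^{3/2}\big)\le A \tag{7.1}$$
for all $x$, all $t\in[T/2,T]$, and all $r\le\sqrt{T/2}$.

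Let $\mathcal C$ be the class of suitable weak solutions on $\mathbb R^3\times(-\infty,0)$ that are weakly continuous in $L^2_{\rm loc}$ up to $t=0$ and satisfy (7.1) for all $x$, all $t\le0$ and all $r>0$. We use two standard facts; see [CKN, Lin, ESS].

**(C) Compactness.** A sequence of suitable weak solutions satisfying (7.1) on cylinders that exhaust $\mathbb R^3\times(-\infty,0)$ has a subsequence converging to an element of $\mathcal C$. The convergence is strong in $L^3$ on bounded cylinders, and weak in $L^2_{\rm loc}$ at every time $t\le0$.

**(R) $\varepsilon$-regularity.** There are $\varepsilon,\gamma>0$, depending only on $A$, with the following property. If a suitable weak solution $v$ satisfies (7.1) and $r^{-2}\iint_{Q_r}|v|^3\le\varepsilon$, then $|\nabla^kv|\le C_{k,A}r^{-1-k}$ on $Q_{\gamma r}$ for every $k$.

Fact (R) follows from the usual criterion, which also requires small pressure, applied on $Q_{2\gamma r}$. Indeed, splitting the pressure into a local and a harmonic part shows that its scaled integral on $Q_{2\gamma r}$ is $O(\gamma A+\gamma^{-2}\varepsilon)$.

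We also have the following consequence of Lemma 5.

**(L)** If $v\in\mathcal C$ and $\partial_3v=0$, then $v=0$.

To see this, let $r\to\infty$ in (7.1). This gives $v\in L^\infty_tL^2(\mathbb R^2)$ and $\nabla v\in L^2(\mathbb R^2\times(-\infty,0))$, so Lemma 5 applies with $\nu=1$.

### 7.2. Blow-up

Suppose that $u$ does not extend beyond $T$. Since $u\in L^3$ and $\pi\in L^{3/2}$ on $\mathbb R^3\times(0,T)$, fact (R) shows that $u$ is bounded near time $T$ for large $|x|$. So there is a singular point $(x_0,T)$.

By (C), for some $r_j\to0$, the solutions $r_ju(x_0+r_jx,\ T+r_j^2t)$ converge to some $v\in\mathcal C$. By (R),
$$\iint_{Q_1(0,0)}|v|^3\ge\varepsilon . \tag{7.2}$$

Under the hypothesis of Proposition 7 we have $p<\infty$, and
$$\int_{T-Lr_j^2}^T\|\partial_3u\|_q^p\,dt\to0\qquad\text{for every }L.$$
Thus $\partial_3v=0$, and (L) contradicts (7.2). This proves Theorem 3 for $3<q\le\infty$.

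### 7.3. The endpoint

Now assume the hypothesis of Theorem 1(2), and let $F=\nabla\Delta^{-1}\partial_3u$. By weak continuity, $F(t)$ is bounded in $L^{3,s}$ for all $t\in[0,T]$, including $t=T$. Taking a weak-$*$ limit of the rescaled fields gives
$$\partial_3v=\operatorname{div}F_\infty,\qquad F_\infty\in L^\infty(-\infty,0;L^{3,s}).$$
Since $s<\infty$, the $L^{3,s}$ norm of $F(T)$ on $B_{Rr_j}(x_0)$ tends to zero for each $R$. Hence
$$\partial_3v(\cdot,0)=0 . \tag{7.3}$$

Let $|y_j|\to\infty$. By dominated convergence in time, $F_\infty(\cdot+y_j,\cdot)\to0$ in $L^1$ on bounded cylinders. So every limit of $v(\cdot+y_j,\cdot)$ given by (C) is independent of $z$, and it vanishes by (L). This has two consequences.

First, take $y_j=je_3$. By (7.3), $v(\cdot,0)=v(\cdot+y_j,0)$, and the right side tends weakly to zero. Thus
$$v(\cdot,0)=0 .$$

Second, by (R) there is $R<\infty$ such that $v$ and each of its spatial derivatives are bounded on $\{|x|>R\}\times(-2,0)$.

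On that set, the vorticity $\omega=\operatorname{curl}v$ satisfies
$$|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|),\qquad \omega(\cdot,0)=0 . \tag{7.4}$$
We use two results of [ESS, Theorems 5.1 and 4.1]. They concern bounded functions that satisfy this differential inequality and have $\partial_t\omega,\nabla^2\omega\in L^2_{\rm loc}$.

* *Backward uniqueness.* On a half-space, such a function vanishes identically if it vanishes at the final time.
* *Unique continuation.* On $B\times I$, with $B$ a ball and $I$ an open interval, such a function vanishes identically if it vanishes on $B'\times I$ for a smaller ball $B'$.

Backward uniqueness gives $\omega=0$ on $\{z>R\}\times(-2,0)$.

The singular set of $v$ in $\mathbb R^3\times(-2,0)$ is relatively closed and lies in $\{|x|\le R\}$. By [CKN], it has zero one-dimensional parabolic Hausdorff measure. Hence almost every $t\in(-2,0)$ has a neighbourhood $I$ such that $v$ and each of its spatial derivatives are bounded on $\mathbb R^3\times I$. There the differential inequality in (7.4) holds in the whole space, and unique continuation gives $\omega(\cdot,t)=0$.

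For these $t$, the field $v(\cdot,t)$ is harmonic. Since $\mathcal M(v(t))<\infty$, it vanishes. This contradicts (7.2) and proves Theorem 1(2).

Corollary 2(b) now gives the case $q=3/2$ of Theorem 3. The remaining range $3/2<q\le3$ is contained in [CFZ]. ∎
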